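\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{tikz}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tTh}{\widetilde{\Theta}}

\begin{document}

\title{Randomized and Quantum Local Search on General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the local search problem, an algorithm queries an unknown function on a known $n$-vertex graph in order to find a local maximum. The deterministic query complexity has long been understood in terms of separators. The randomized and quantum complexities have been determined for special families such as grids and hypercubes, but in general only up to a polynomial. We determine both, up to polylogarithmic factors, on every graph of polylogarithmic degree. Let $M_p$ be the largest mass that can be spread over the vertices so that the lighter side of a cut with $b$ edges, or a single vertex of degree $b$, never carries more than $b^p$. We show that the randomized complexity is $\tTh(M_2^{1/2})$ and the quantum complexity is $\tTh(M_{3/2}^{1/3})$. In particular, quantum local search on bounded-degree expanders takes $\tTh(n^{1/3})$ queries. With no assumption on the degree, we show that up to polylogarithmic factors, randomization gives at most a quadratic speedup over deterministic local search, and quantum computation at most a cubic speedup. Both exponents are optimal.
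\end{abstract}

\section{Introduction}\label{sec:intro}

A hiker lost in fog can always find a summit: she walks uphill until she cannot. The walk may be very long, however. If she can ask for the altitude of any point on her map, she has two better options. She can survey a line that cuts the map in half, and discard the half that lies downhill from its highest point. Or she can sample a few random points and start walking from the best one.

Which option should she choose? That depends on the map, which for us is a graph. Cutting works well on a path and badly on an expander, where sampling is far better. A general graph may look like a path at some scales and like an expander at others, and it is not clear which of its features matter.

For deterministic algorithms, what matters is the size of boundaries~\cite{LTT}. Plaut and Roughgarden~\cite{PR} put this principle to work in fair division. They used a boundary estimate to show that local search is hard on the Odd graph, and then planted that hard instance inside a valuation function. Their boundary argument applies only to deterministic algorithms. For randomized algorithms they had to rely on the symmetry of the Odd graph.

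Do boundaries also govern randomized and quantum local search? This paper shows that they do, and identifies the formula in each case.

\subsection{Applications}

Local search is a standard source of query lower bounds for problems whose solutions are guaranteed by a potential function. Examples include envy-free up to any good (EFX) allocations~\cite{PR}, certain equilibria of simultaneous auctions~\cite{DFK}, and stationary points of smooth functions~\cite{BM}. In such applications a vertex is a candidate solution, described by about $\log n$ bits, and it has polynomially many neighbors in terms of this description length. The relevant graphs therefore have polylogarithmic degree, which is the range in which our bounds are tight.

\subsection{Prior work}

Let $\Delta$ denote the maximum degree and $\tw$ the treewidth. Several of the results below were stated in terms of a separation number, which agrees with treewidth up to logarithmic factors.

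Llewellyn, Tovey, and Trick~\cite{LTT} and Alth\"ofer and Koschnick~\cite{AK} showed that the deterministic query complexity is $\tTh(\tw+\Delta)$. Aldous~\cite{Aldous} introduced the sample-and-climb algorithm, which uses $O(\sqrt{n\Delta})$ queries. Aaronson~\cite{Aaronson} gave a quantum version with $O(n^{1/3}\Delta^{1/6})$ queries. Quantum algorithms based on separators appear in~\cite{Verhoeven,Zhang}.

Matching or nearly matching lower bounds are known for hypercubes and grids~\cite{Aldous,Aaronson,Zhang,SY}. Low dimensions have been the most difficult. For example, Sun and Yao~\cite{SY} proved a quantum bound of $\Omega(k^{1-\delta})$ on the grid $[k]^3$, for every fixed $\delta>0$. For vertex-transitive graphs of polylogarithmic diameter, Dinh and Russell~\cite{DR} proved a randomized bound of $\tOm(n^{1/2})$ and a quantum bound of $\tOm(n^{1/4})$.

Aaronson~\cite{Aaronson} asked how the three complexities are related on general graphs. Santha and Szegedy~\cite{SS} showed that they are polynomially related, by way of a quantum lower bound of $\tOm((\tw/\Delta)^{1/8})$. Br\^anzei, Choo, and Recker~\cite{BCR} proved a randomized bound of $\tOm((\tw/\Delta)^{1/4})$. They also proved a bound in terms of the congestion of all-pairs routing, which gives $\Omega(\sqrt n/\log n)$ on bounded-degree expanders. These two papers are the closest to ours. They leave polynomial gaps in both models, even for bounded degree, and we know of no earlier graph parameter that closes either gap.

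\subsection{Our contributions}

Table~\ref{tbl:results} compares our bounds with the earlier ones.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{l|l|c|c}
Graphs & Model & Earlier work & This paper\\ \hline\hline
polylog degree & randomized & $\tw^{1/4}$ to $\min(\tw,n^{1/2})$ & $M_2^{1/2}$ (Thms.~\ref{thm:lower}, \ref{thm:upper})\\
 & quantum & $\tw^{1/8}$ to $\min(\tw^{1/2},n^{1/3})$ & $M_{3/2}^{1/3}$ (Thms.~\ref{thm:lower}, \ref{thm:upper})\\ \hline
any degree & randomized & $\geq(\tw/\Delta)^{1/4}$ & $\geq\tw^{1/2}$ (Thm.~\ref{thm:tw})\\
 & quantum & $\geq(\tw/\Delta)^{1/8}$ & $\geq\tw^{1/3}$ (Thm.~\ref{thm:tw})\\ \hline
Odd graphs & quantum & $n^{1/4}$ to $n^{1/3}$ & $n^{1/3}$ (Sec.~\ref{sec:efx})
\end{tabular}
\caption{The query complexity of local search, ignoring factors polylogarithmic in $n$.}
\label{tbl:results}
\end{table}

\subsubsection{A characterization by boundaries}

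We define a graph parameter $M_p(G)$, the \emph{boundary mass}, which depends only on the sizes of the cuts of $G$ (Definition~\ref{def:mass}). Our main result is that for every connected graph, the randomized and quantum query complexities satisfy
\begin{align*}
\Omega\Big(\frac{M_2(G)^{1/2}}{\Delta^2\log^4n}\Big)&\leq R[LS(G)]\leq O\big(M_2(G)^{1/2}\log^3n\big),\\
\Omega\Big(\frac{M_{3/2}(G)^{1/3}}{\Delta^2\log^4n}\Big)&\leq Q[LS(G)]\leq O\big(M_{3/2}(G)^{1/3}\log^3n\big).
\end{align*}

Section~\ref{sec:lower} proves the lower bounds. Like the lower bound of~\cite{PR}, they involve a boundary estimate and a planted instance of local search, but here the boundary estimate is what makes the planting possible. We construct hard graphs whose boundaries are small at every scale. A routing theorem of R\"acke~\cite{Racke} lets us plant them in any graph whose boundaries are larger.

Section~\ref{sec:upper} proves the upper bounds. If the boundary mass is small, linear programming duality provides a partition of the graph whose parts have small boundaries in aggregate. We sample and climb on these boundaries, and then recurse into one part. Thus the hiker's two options, suitably combined, are essentially all she has.

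\subsubsection{The largest possible speedups}

Section~\ref{sec:speedups} treats graphs of arbitrary degree. We show that the deterministic complexity is always $\tO(R^2)$ and $\tO(Q^3)$, where $R$ and $Q$ are the randomized and quantum complexities. This gives the optimal exponents in the theorem of Santha and Szegedy.

\subsubsection{Consequences}

Section~\ref{sec:consequences} shows that for polylogarithmic degree, $Q$ always lies between $R^{1/2}$ and $R^{2/3}$, up to polylogarithmic factors. Both quantities can be estimated to this accuracy in time polynomial in $n$. We also obtain nearly tight quantum bounds for expanders, for grids of dimension three and four, and, through the reduction of~\cite{PR}, for two-player EFX.

\section{Model}\label{sec:model}

Throughout, $G=(V,E)$ is a connected simple graph with $n\geq2$ vertices and maximum degree $\Delta$. For $S\subseteq V$, the \emph{boundary} $\partial S$ is the set of edges with exactly one endpoint in $S$. The notation $\tO$, $\tOm$, $\tTh$ hides factors polylogarithmic in $n$.

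An instance of \textsc{Local Search} on $G$ is a function $f:V\to\{0,\dots,W\}$. The goal is to output a \emph{local maximum}, a vertex $v$ such that $f(v)\geq f(u)$ for every neighbor $u$. The algorithm knows $G$ and $W$, and is charged only for queries to $f$. A classical query at $v$ returns $f(v)$. A quantum query applies the unitary $|v,z,w\rangle\mapsto|v,z\oplus f(v),w\rangle$.

We write $D[LS(G)]$, $R[LS(G)]$, and $Q[LS(G)]$ for the deterministic, randomized, and quantum query complexities, in the worst case over $W$ and $f$. The last two allow error probability $1/3$. All three are at least $1$, since any vertex can be the unique local maximum. Our algorithms only compare values, and our lower bounds need only $W\leq n^{O(1)}$.

For $\mu:V\to\mathbb{R}_{\geq0}$, let $\mu(S)=\sum_{v\in S}\mu(v)$.

\begin{definition}\label{def:mass}
A function $\mu:V\to\mathbb{R}_{\geq0}$ is \emph{$p$-admissible} if
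\begin{align}
\mu(v)&\leq\deg(v)^p&&\text{for all }v\in V,\label{eq:vertex}\\
\min\big(\mu(S),\mu(V\setminus S)\big)&\leq|\partial S|^p&&\text{for all }S\subseteq V.\label{eq:cut}
\end{align}
The \emph{boundary mass} $M_p(G)$ is the maximum of $\mu(V)$ over all $p$-admissible $\mu$.
\end{definition}

The maximum exists by compactness, and $1\leq M_p(G)\leq n\Delta^p$.

We treat the two models together by fixing a pair of constants:
\[
(p,q)=(2,2)\ \text{ in the randomized model},\qquad (p,q)=(3/2,4)\ \text{ in the quantum model}.
\]
In both cases $(2q)^{1/p}=q$. The exponent $1-1/p$ equals $1/2$ in the first case and $1/3$ in the second.

\section{Query complexity lower bound}\label{sec:lower}

In Section~\ref{sec:ruler}, we define a family of graphs and show that local search on them is hard. In Section~\ref{sec:embedding}, we show that hardness passes from one graph to another along any embedding of low congestion. In Section~\ref{sec:planting}, we use an admissible function to construct such an embedding.

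\subsection{Local search on ruler graphs}\label{sec:ruler}

For a positive integer $t$, let $\nu(t)$ be the largest $j$ such that $2^j$ divides $t$. The sequence $\nu(1),\nu(2),\ldots=0,1,0,2,0,1,0,\ldots$ gives the heights of the marks on a ruler.

\begin{definition}
Let $\ell\geq1$, $T=2^\ell$, and $\Sigma=\{0,\dots,q-1\}$. The \emph{ruler graph} $H_{q,\ell}$ has a vertex $(t,x)$ for each $t\in\{0,\dots,T-1\}$ and each string $x=(x_0,\dots,x_{\ell-1})\in\Sigma^\ell$. For $1\leq t\leq T-1$, there is an edge between $(t-1,x)$ and $(t,y)$ whenever $x$ and $y$ agree in all digits other than $\nu(t)$.
\end{definition}

We call $t$ the \emph{layer} of $(t,x)$; see Figure~\ref{fig:ruler}. The graph has $N=(2q)^\ell$ vertices and degree at most $2q$, and $T=N^{1-1/p}$. It is connected, because every digit can be changed on the way from the first layer to the last.

\begin{figure}[ht]
\centering
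\begin{tikzpicture}[x=1.8cm,y=0.7cm]
\draw[dashed,rounded corners] (-0.2,-0.4) rectangle (1.2,1.4);
\foreach \t/\a/\b in {0/0/1,0/2/3,1/0/2,1/1/3,2/0/1,2/2/3}{
\draw (\t,\a)--(\t+1,\a) (\t,\b)--(\t+1,\b) (\t,\a)--(\t+1,\b) (\t,\b)--(\t+1,\a);}
\foreach \t in {0,...,3}{\foreach \a in {0,...,3}{
\node[draw,circle,fill=blue!20,inner sep=2.5pt] at (\t,\a) {};}}
\end{tikzpicture}
\caption{The ruler graph $H_{2,2}$, with one column per layer. The dashed box is a block of level $1$, as defined in the proof of Lemma~\ref{lem:interval}.}
\label{fig:ruler}
\end{figure}

Our hard instances hide a random path that advances by one layer per step. The use of a clock coordinate is due to Zhang~\cite{Zhang}, and the analysis follows the adversary arguments of~\cite{Ambainis,Aaronson,Zhang}. Paths that are unpredictable at every scale were constructed in~\cite{BPP}, and have been used for lower bounds on grids~\cite{SY,BM}. Ruler graphs are designed so that the uniformly random path has this property.

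Each sequence $a=(a_1,\dots,a_{T-1})\in\Sigma^{T-1}$ defines a path $z_0(a),\dots,z_{T-1}(a)$. It starts at $z_0=(0,0^\ell)$, and step $t$ moves to layer $t$ and overwrites digit $\nu(t)$ with $a_t$. Define
\[
f_a(v)=\begin{cases}N+t&\text{if }v=z_t(a),\\ N-\dist(v,z_0)&\text{if $v$ is not on the path.}\end{cases}
\]
A vertex off the path has a better neighbor closer to $z_0$. A vertex on the path, other than the last, is beaten by its successor. Thus $z_{T-1}(a)$ is the only local maximum of $f_a$.

For $1\leq s\leq T-1$, an \emph{$s$-pair} is a random pair $(a,b)$ drawn as follows. The sequence $a$ is uniform, $b_t=a_t$ for $t<s$, and $b_s,\dots,b_{T-1}$ are fresh uniform symbols. The pairs $(a,b)$ and $(b,a)$ have the same distribution. Moreover,
\begin{equation}\label{eq:differ}
f_a(v)\neq f_b(v)\quad\Longrightarrow\quad v\in\{z_t(a),z_t(b)\}\text{ for some }t\geq s.
\end{equation}

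\begin{lemma}\label{lem:spread}
Let $(a,b)$ be an $s$-pair. For every $t\geq s$ and every vertex $v$,
\[
\Pr[z_t(b)=v\mid a]\leq\Big(\frac{2}{t-s+1}\Big)^{\log_2q}.
\]
\end{lemma}

\begin{proof}
Let $j=\lfloor\log_2(t-s+1)\rfloor$. For each $i<j$, the range $\{s,\dots,t\}$ contains an integer congruent to $2^i$ modulo $2^{i+1}$. Let $t_i$ be the last one. Then digit $i$ of $z_t(b)$ is the fresh symbol $b_{t_i}$. The indices $t_i$ are distinct, so given $a$, these $j$ digits are independent and uniform. The probability is therefore at most $q^{-j}$, and $2^j>(t-s+1)/2$.
\end{proof}

\begin{lemma}\label{lem:rand}
$R[LS(H_{2,\ell})]\in\Omega(T/\log T)$.
\end{lemma}

\begin{proof}
Take an optimal algorithm, and add one query so that it always queries its output. By averaging over its coins, we obtain a deterministic algorithm with $r\leq R[LS(H_{2,\ell})]+1$ queries that is correct on $f_a$ for at least two thirds of all $a$.

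Choose $s$ uniformly from $\{1,\dots,T-1\}$, and let $(a,b)$ be an $s$-pair. Say that $a$ \emph{finds} $b$ if the run on $f_a$ queries $z_t(b)$ for some $t\geq s$. With probability at least $1/3$, the runs on $f_a$ and $f_b$ are both correct. Suppose that this happens. If the two runs receive the same answers throughout, both output and query $z_{T-1}(b)$, so $a$ finds $b$. Otherwise, consider the first query on which the answers differ. Both runs make this query, so by~\eqref{eq:differ}, one of $a$ and $b$ finds the other. By symmetry, $\Pr[a\text{ finds }b]\geq1/6$.

On the other hand, $a$ determines the $r$ queries of its run. By Lemma~\ref{lem:spread}, a query in layer $t$ finds $b$ with probability at most
\[
\frac1{T-1}\sum_{s=1}^t\frac2{t-s+1}\leq\frac{2(1+\ln T)}{T-1}.
\]
Therefore $r\geq(T-1)/(12(1+\ln T))$.
\end{proof}

\begin{lemma}\label{lem:quant}
$Q[LS(H_{4,\ell})]\in\Omega(T/\log T)$.
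\end{lemma}

\begin{proof}
Let $\psi_a$ be the state of the algorithm on input $f_a$ at a given moment, and define
\[
\Phi=\sum_{s=1}^{T-1}\E_s\big[\,|\langle\psi_a,\psi_b\rangle|\,\big],
\]
where $\E_s$ is the expectation over an $s$-pair. Initially $\Phi=T-1$, and only queries can change $\Phi$.

Since $\nu(T-1)=0$, digit $0$ of $z_{T-1}(a)$ is $a_{T-1}$. So for every $s$, the unique local maxima of $f_a$ and $f_b$ differ with probability at least $3/4$. When they differ, one measurement distinguishes the final states with error at most $1/3$, which implies $|\langle\psi_a,\psi_b\rangle|\leq2\sqrt2/3$~\cite{Ambainis}. Hence $\Phi$ falls by at least $\frac34(1-\frac{2\sqrt2}3)(T-1)$ in total. It remains to show that one query changes $\Phi$ by $O(\log T)$.

Just before the query, let $\alpha_a(v)$ be the norm of the component of $\psi_a$ whose query register holds $v$. Let
\[
m_t=\E_a\sum_{v\text{ in layer }t}\alpha_a(v)^2,\qquad\text{so that}\qquad\sum_tm_t=1.
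\]
The query changes $\langle\psi_a,\psi_b\rangle$ by at most $2\sum\alpha_a(v)\alpha_b(v)$, where the sum is over all $v$ with $f_a(v)\neq f_b(v)$. By~\eqref{eq:differ} and the symmetry of $s$-pairs, it changes $\Phi$ by at most
\begin{equation}\label{eq:change}
4\sum_{s=1}^{T-1}\sum_{t=s}^{T-1}\E_s\big[\alpha_a(z_t(b))\,\alpha_b(z_t(b))\big].
\end{equation}
Lemma~\ref{lem:spread} gives $\E_s[\alpha_a(z_t(b))^2]\leq4m_t/(t-s+1)^2$. Since $b$ is uniform, we also have $\E_s[\alpha_b(z_t(b))^2]\leq m_t$. By the Cauchy--Schwarz inequality, \eqref{eq:change} is at most
\[
4\sum_{t=1}^{T-1}m_t\sum_{s=1}^t\frac2{t-s+1}\leq8(1+\ln T).\qedhere
\]
\end{proof}

\subsection{Local search on an embedded graph reduces to local search on $G$}\label{sec:embedding}

\begin{definition}
An \emph{embedding} of a graph $H$ in $G$ consists of a map $\varphi:V(H)\to V$ and, for each edge $e=\{y,z\}$ of $H$, a simple path $P_e$ in $G$ between $\varphi(y)$ and $\varphi(z)$. The path is a single vertex if $\varphi(y)=\varphi(z)$. The \emph{congestion} is the maximum, over $v\in V$, of the number of edges $e$ with $v\in P_e$.
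\end{definition}

Babichenko, Dobzinski, and Nisan~\cite{BDN} transferred lower bounds for local search along embeddings with disjoint paths. We need to let the paths cross. This turns out to be harmless: a climber who reaches a crossing can switch to the higher path.

\begin{lemma}\label{lem:embed}
Let $H$ be a connected graph with at least two vertices. If $H$ embeds in $G$ with congestion $c$, then
\[
R[LS(H)]\leq6c\cdot R[LS(G)]\qquad\text{and}\qquad Q[LS(H)]\leq6c\cdot Q[LS(G)].
\]
\end{lemma}

\begin{proof}
Let $g$ be an instance on $H$. Number the vertices of $H$ from $0$, and replace $g(y)$ by $|V(H)|\,g(y)$ plus the number of $y$. This makes $g$ injective and creates no new local maxima.

For an edge $e=\{y,z\}$ with $g(y)<g(z)$, and a vertex $v\in P_e$ that is $i$ steps from $\varphi(z)$ along $P_e$, let
\[
f_e(v)=n\,(g(z)+2)-i.
\]
Since $0\leq i<n$, we have $f_e(v)>n$. Let $Y$ be the set of vertices that lie on some path $P_e$, and define
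\[
f(v)=\begin{cases}\max_{e:\,v\in P_e}f_e(v)&\text{if }v\in Y,\\ n-\dist(v,Y)&\text{otherwise.}\end{cases}
\]

Let $v$ be a local maximum of $f$. Every vertex outside $Y$ has a better neighbor, so $v\in Y$. Let $e$ attain the maximum at $v$, and let $z$ be the better endpoint of $e$. If $v\neq\varphi(z)$, the next vertex of $P_e$ toward $\varphi(z)$ has value at least $f(v)+1$. Therefore $v=\varphi(z)$ and $f(v)=n(g(z)+2)$. If $z$ had a neighbor $z'$ with $g(z')>g(z)$, then $v$ would lie on the path for $\{z,z'\}$, and so $f(v)\geq n(g(z)+3)-(n-1)$, a contradiction. Thus $z$ is a local maximum of $g$.

The value $f(v)$ depends on $g$ at no more than $2c$ vertices, and these vertices are determined by $v$. So a classical query to $f$ costs $2c$ queries to $g$. A quantum query costs $4c$, since the values must also be uncomputed. Recovering $z$ from $v$ costs $2c$ more. The lemma follows because both complexities on $G$ are at least $1$.
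\end{proof}

We will find embeddings by randomized rounding~\cite{RT}.

\begin{lemma}\label{lem:round}
Fix $\varphi$, and suppose that the paths $P_e$ can be chosen independently at random so that every vertex lies on at most $\lambda$ of them in expectation. Then $H$ embeds in $G$ with congestion $O(\lambda+\log n)$.
\end{lemma}

\begin{proof}
By a Chernoff bound, a given vertex lies on $c\geq6\lambda$ or more paths with probability at most $2^{-c}$. Take $c=6\lambda+\log_2n+1$ and apply a union bound.
\end{proof}

\subsection{Large boundaries make room for a ruler graph}\label{sec:planting}

\subsubsection{Boundaries of ruler graphs}

Write $t_j$ for bit $j$ of $t$. We number the vertices of $H_{q,\ell}$ from $0$ to $N-1$ by giving $(t,x)$ the number $\sum_{j<\ell}(qt_j+x_j)(2q)^j$. An \emph{interval} is a set of consecutively numbered vertices.

\begin{lemma}\label{lem:interval}
Every interval $I$ of $H_{q,\ell}$ satisfies $|\partial I|\leq256\,|I|^{1/p}$.
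\end{lemma}

\begin{proof}
A \emph{block of level $j$} is a set obtained by fixing $t_i$ and $x_i$ for all $i\geq j$. It is an interval of $(2q)^j$ vertices, with $q^j$ vertices in each of $2^j$ consecutive layers. If $t-1$ and $t$ are both among these layers, then $\nu(t)<j$, so no edge between them leaves the block. The only edges that leave go backward from the first layer or forward from the last. There are at most $2q^{j+1}$ of these.

Let $I$ be nonempty, and let $J=\lfloor\log_{2q}|I|\rfloor$. The blocks form a $2q$-ary tree. The maximal blocks contained in $I$ partition $I$, and they include at most $4q$ blocks of each level $j\leq J$. Therefore
\[
|\partial I|\leq\sum_{j=0}^J8q^{j+2}\leq16q^2q^J=16q^2\big((2q)^J\big)^{1/p}\leq256\,|I|^{1/p}.\qedhere
\]
\end{proof}

\subsubsection{Routing through a hierarchy of cuts}

A family of sets is \emph{laminar} if any two members are nested or disjoint. The next theorem is due to R\"acke. The polynomial-time construction is due to Harrelson, Hildrum, and Rao.

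\begin{theorem}[\cite{Racke,HHR}]\label{thm:racke}
For every $G$, one can compute in polynomial time a laminar family $\mathcal L$ of nonempty subsets of $V$, containing $V$ and all singletons, with the following property. Consider any demands between pairs of vertices such that, for each $S\in\mathcal L$, the total demand between $S$ and $V\setminus S$ is at most $|\partial S|$. Then the demands can be routed simultaneously by a fractional flow that puts $O(\log^3n)$ units on each edge.
\end{theorem}

So we only need to place the ruler graph in $G$ in a way that respects the cuts in $\mathcal L$. We do this by lining up both graphs and matching them in order. Comparing two networks through their decomposition trees is an idea familiar from Leiserson's work on fat-trees~\cite{Leiserson}.

\begin{theorem}\label{thm:lower}
For every connected graph $G$,
\[
R[LS(G)]\in\Omega\Big(\frac{M_2(G)^{1/2}}{\Delta^2\log^4n}\Big)\qquad\text{and}\qquad Q[LS(G)]\in\Omega\Big(\frac{M_{3/2}(G)^{1/3}}{\Delta^2\log^4n}\Big).
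\]
\end{theorem}

\begin{proof}
Let $\mu$ be $p$-admissible with $\mu(V)=M=M_p(G)$. The claim is trivial if $M<2q$. Otherwise, choose $\ell\geq1$ so that $N=(2q)^\ell$ satisfies $M/(2q)<N\leq M$, and let $H=H_{q,\ell}$. Scale $\mu$ down so that $\mu(V)=N$. It remains admissible.

Since $\mathcal L$ is laminar, we can order $V$ so that every member of $\mathcal L$ is consecutive. In this order, cut $[0,N)$ into half-open segments, one of length $\mu(v)$ for each $v\in V$. Let $\varphi$ send vertex number $i$ of $H$ to the vertex whose segment contains $i$. For each edge $\{y,z\}$ of $H$ with $\varphi(y)\neq\varphi(z)$, create one unit of demand between $\varphi(y)$ and $\varphi(z)$.

Consider $S\in\mathcal L$ with $S\neq V$. The set $\varphi^{-1}(S)$ is an interval with at most $\mu(S)+1$ vertices. Its complement is a union of at most two intervals, each with at most $\mu(V\setminus S)+1$ vertices. Apply Lemma~\ref{lem:interval} to the side of smaller mass. The demand between $S$ and $V\setminus S$ is at most
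\[
512\,\big(\min(\mu(S),\mu(V\setminus S))+1\big)^{1/p}\leq512\,\big(|\partial S|^p+1\big)^{1/p}\leq1024\,|\partial S|.
\]
Here we used~\eqref{eq:cut}, and then $|\partial S|\geq1$, which holds because $G$ is connected.

By Theorem~\ref{thm:racke}, the demands can be routed with $O(\log^3n)$ units on each edge. Decompose the flow of each demand into simple paths, and pick one path at random in proportion to its flow. A vertex $v$ lies on $O(\Delta\log^3n)$ of these paths in expectation. The edges of $H$ with both endpoints mapped to $v$ contribute at most $2q(\mu(v)+1)$ further paths, which is $O(\Delta^2)$ by~\eqref{eq:vertex}. By Lemma~\ref{lem:round}, $H$ embeds in $G$ with congestion $O(\Delta^2\log^3n)$.

By Lemma~\ref{lem:rand} or Lemma~\ref{lem:quant}, local search on $H$ requires $\Omega(T/\log T)$ queries. We have $T=N^{1-1/p}\in\Omega(M^{1-1/p})$, and $\log T\in O(\log n)$ because $M\leq n^3$. Lemma~\ref{lem:embed} completes the proof.
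\end{proof}

\section{A matching algorithm}\label{sec:upper}

We first show that a graph of small boundary mass can be cut into parts cheaply. We then use these partitions to halve the search space repeatedly.

\subsection{From boundary mass to partitions}

The next proof finds a cover and then uncrosses it, a method used in min-max graph partitioning~\cite{Bansal}.

\begin{lemma}\label{lem:partition}
For every $U\subseteq V$ with $|U|\geq2$, there is a partition $\mathcal P$ of $V$ such that $|S\cap U|\leq|U|/2$ for all $S\in\mathcal P$, and
\[
\sum_{S\in\mathcal P}|\partial S|^p\leq(1+\ln n)\,M_p(G).
\]
\end{lemma}

\begin{proof}
Call $S$ \emph{small} if $|S\cap U|\leq|U|/2$, and give it the cost $|\partial S|^p$. Consider the linear program that maximizes $\mu(V)$ subject to $\mu\geq0$ and $\mu(S)\leq|\partial S|^p$ for every small $S$. Every singleton is small, and every cut has a small side. So every feasible $\mu$ is $p$-admissible, and the optimum is at most $M_p(G)$.

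The dual program asks for a cheapest fractional cover of $V$ by small sets. The greedy set cover algorithm is within a factor of $1+\ln n$ of the fractional optimum~\cite{Chvatal}. Hence some cover by small sets has cost at most $(1+\ln n)M_p(G)$. Among all such covers, take one that minimizes the sum of the sizes of its sets.

Suppose that two of its sets $A$ and $B$ intersect. Checking each edge separately shows that
\[
|\partial(A\setminus B)|+|\partial(B\setminus A)|\leq|\partial A|+|\partial B|.
\]
So we may assume that $|\partial(A\setminus B)|\leq|\partial A|$. Replacing $A$ by $A\setminus B$ gives a cover by small sets with no greater cost and smaller total size, a contradiction. Thus the cover is a partition.
\end{proof}

\subsection{Sampling and climbing on the boundaries}

Break ties in $f$ by a fixed order on $V$, so that any two vertices compare strictly. For a list $L$ of vertices, let $\textsc{Best}(L)$ be the best vertex in $L$. Computing it takes $|L|$ classical queries. It takes $O(\sqrt{|L|}\log n)$ quantum queries with error at most $1/(20n^2)$, by repeating the algorithm of D\"urr and H{\o}yer~\cite{DH}.

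Given a partition $\mathcal P$, let $S(x)$ be the part containing $x$. For a part $S$, let $F(S)$ be the set of all endpoints of edges in $\partial S$, both inside and outside $S$. Define
\[
w(x)=|\partial S(x)|^{p-1}\qquad\text{and}\qquad C=(1+\ln n)\,M_p(G).
\]
Up to a logarithmic factor, $w(x)$ is the cost of searching $F(S(x))$ in the model at hand.

Algorithm~\ref{alg:search} adapts the algorithms of Aldous~\cite{Aldous} and Aaronson~\cite{Aaronson}. One climbing step searches the whole boundary of the current part, and a vertex is sampled in proportion to the cost of a step from it.

\begin{algorithm}[ht]
\caption{Find a local maximum}\label{alg:search}
\begin{algorithmic}[1]
\State $U\gets V$, and $u\gets$ any vertex
\While{$|U|\geq2$}
\State $\mathcal P\gets$ the partition for $U$ given by Lemma~\ref{lem:partition}
\State $X\gets U\cap\bigcup_{S\in\mathcal P}F(S)$
\If{$X\neq\emptyset$}
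\State $L\gets\lceil C^{1/p}\ln(10n)\rceil$ independent samples from $X$, drawn in proportion to $w$
\State $u\gets\textsc{Best}(L\cup\{u\})$ \Comment{Sample}
\EndIf
\Repeat
\State $u\gets\textsc{Best}\big((F(S(u))\cap U)\cup\{u\}\big)$ \Comment{Climb}
\Until{$u$ is unchanged}
\State $U\gets U\cap S(u)$ \Comment{Recurse into one part}
\EndWhile
\State \textbf{return} $u$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:upper}
For every connected graph $G$,
\[
R[LS(G)]\in O\big(M_2(G)^{1/2}\log^3n\big)\qquad\text{and}\qquad Q[LS(G)]\in O\big(M_{3/2}(G)^{1/3}\log^3n\big).
\]
\end{theorem}

\begin{proof}
Call each iteration of the while-loop a \emph{phase}. Each phase at least halves $U$, so there are at most $\log_2n$ phases. Assume for now that \textsc{Best} never errs.

We first prove correctness. We claim that between phases, $u\in U$, and $u$ is better than every vertex outside $U$ that has a neighbor in $U$. This is vacuous initially. During a phase, $u$ stays in $U$ and never gets worse. When the climb ends, let $S=S(u)$, and let $y\notin U\cap S$ have a neighbor in $U\cap S$. If $y\notin U$, then $u$ is better than $y$ by induction. If $y\in U$, then $y\notin S$, so $y\in F(S)\cap U$, and $u$ is better than $y$ because the climb ended. This proves the claim. When $U=\{u\}$, it says that $u$ is a local maximum.

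We next bound the cost of a phase. Let $K=C^{1-1/p}$. Every part satisfies $|\partial S|^p\leq C$, so $w(x)\leq K$ for all $x\in V$. A part $S$ contains at most $|\partial S|$ vertices of $X$, so
\[
\sum_{x\in X}w(x)\leq\sum_{S\in\mathcal P}|\partial S|^p\leq C.
\]

Call the phase \emph{good} if, when the climb begins, the vertices of $X$ that are better than $u$ have total weight less than $K$. This always holds if $X$ has total weight less than $K$. Otherwise, list $X$ from best to worst, and take the shortest prefix of weight at least $K$. The phase is good if some sample lands in this prefix. Each sample does so with probability at least $K/C=C^{-1/p}$. So the phase is good with probability at least $1-1/(10n)$.

A climbing step from $x$ searches at most $3|\partial S(x)|$ vertices. It therefore costs $O(w(x))$ classical queries or $O(w(x)\log n)$ quantum queries. Apart from the starting vertex, the climb visits distinct vertices of $X$, all better than the starting vertex. In a good phase, the visited vertices thus have total weight at most $2K$.

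In the randomized model $C^{1/p}=K$, so a good phase, including the sample, costs $O(K\log n)$ queries, where $K=C^{1/2}$. In the quantum model $C^{1/p}=K^2$, so a good phase costs $O(K\log^{3/2}n)$ queries, where $K=C^{1/3}$. In both cases this is $O(M_p(G)^{1-1/p}\log^2n)$. If all phases are good, the total is within the stated bound. We halt the algorithm if it ever exceeds that bound.

Some phase fails to be good with probability at most $1/10$. An error-free execution calls \textsc{Best} at most $n+1$ times per phase, and so at most $2n^2$ times overall. The quantum implementation therefore departs from it with probability at most $1/10$. The total error is less than $1/3$.
\end{proof}

\section{The largest possible speedups}\label{sec:speedups}

Theorem~\ref{thm:lower} loses a factor of $\Delta^2$. In this section we prove bounds in terms of treewidth that have no such loss. We embed the ruler graph using concurrent flows, as Marx~\cite{Marx} did for hard instances of constraint satisfaction.

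A set $X$ is a \emph{balanced separator} for $U\subseteq V$ if every component of $G-X$ contains at most $|U|/2$ vertices of $U$. A \emph{separation} is a pair $(A,B)$ with $A\cup B=V$ and no edge between $A\setminus B$ and $B\setminus A$. We need two known results.

\begin{lemma}[\cite{RS,FG}]\label{lem:separator}
Every $U\subseteq V$ has a balanced separator of size at most $\tw(G)+1$. If $\tw(G)>3k$, then some set of $2k+1$ vertices has no balanced separator of size at most $k$.
\end{lemma}

\begin{lemma}[\cite{LR,FHL}]\label{lem:flow}
Let $U\subseteq V$, and suppose that every separation satisfies $|A\cap B|\geq\alpha\,|A\cap U|\,|B\cap U|$. Then one can simultaneously send $\Omega(\alpha/\log n)$ units of flow between every ordered pair of vertices of $U$, so that the paths containing any given vertex carry at most one unit in total.
\end{lemma}

\begin{theorem}\label{thm:tw}
For every connected graph $G$,
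\[
R[LS(G)]\in\Omega\Big(\frac{\tw(G)^{1/2}}{\log^2n}\Big)\qquad\text{and}\qquad Q[LS(G)]\in\Omega\Big(\frac{\tw(G)^{1/3}}{\log^2n}\Big).
\]
\end{theorem}

\begin{proof}
We may assume that $\tw(G)\geq13$. Let $k=\lfloor(\tw(G)-1)/3\rfloor$, and let $U$ be the set of $2k+1$ vertices from Lemma~\ref{lem:separator}.

Consider a separation $(A,B)$. By symmetry, assume that $B\setminus A$ contains at most $k$ vertices of $U$. Let $r$ be the number of vertices of $U$ in $A\setminus B$. If $r\leq k$, then $A\cap B$ is a balanced separator, so $|A\cap B|\geq k+1\geq|B\cap U|/2$. If $r>k$, then adding $r-k$ of these $r$ vertices to $A\cap B$ gives a balanced separator, so $|A\cap B|\geq2k+1-r=|B\cap U|$. Thus Lemma~\ref{lem:flow} applies with $\alpha=1/(2|U|)$. After scaling, we have a flow of $1/|U|$ between every ordered pair of $U$, with $O(\log n)$ units through each vertex.

Choose $\ell\geq1$ so that $|U|/(2q)<(2q)^\ell\leq|U|$, and let $\varphi$ map the vertices of $H_{q,\ell}$ injectively into $U$. For each edge $\{y,z\}$, choose $u\in U$ uniformly. Follow a random flow path from $\varphi(y)$ to $u$ and another from $u$ to $\varphi(z)$, and shorten the result to a simple path. Each vertex of $U$ is an endpoint for at most $2q$ edges, so every vertex of $G$ lies on $O(\log n)$ paths in expectation. By Lemma~\ref{lem:round}, there is an embedding with congestion $O(\log n)$. The theorem now follows from Lemmas~\ref{lem:rand}, \ref{lem:quant}, and~\ref{lem:embed}.
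\end{proof}

The following bounds are known~\cite{LTT,AK,SS}. A short proof is in Appendix~\ref{sec:additional}.

\begin{lemma}\label{lem:known}
For every connected graph $G$, we have $D[LS(G)]\in O((\tw(G)+\Delta)\log n)$, $R[LS(G)]\in\Omega(\Delta)$, and $Q[LS(G)]\in\Omega(\sqrt\Delta)$.
\end{lemma}

\begin{theorem}\label{thm:speedup}
For every connected graph $G$,
\[
D[LS(G)]\in O\big(R[LS(G)]^2\log^5n\big)\qquad\text{and}\qquad D[LS(G)]\in O\big(Q[LS(G)]^3\log^7n\big).
\]
The exponents $2$ and $3$ cannot be reduced, whatever the power of $\log n$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:tw} and Lemma~\ref{lem:known}, $\tw(G)+\Delta$ is both $O(R[LS(G)]^2\log^4n)$ and $O(Q[LS(G)]^3\log^6n)$. Substituting into the deterministic bound of Lemma~\ref{lem:known} gives the two relations.

For tightness, take the Odd graph $K(2k+1,k)$, whose vertices are the $k$-subsets of a $(2k+1)$-set, with an edge between disjoint subsets. It has degree $k+1\in O(\log n)$, and Plaut and Roughgarden~\cite{PR} showed that its deterministic complexity is $\Omega(n/k)$. Since $M_p\leq n\Delta^p$, its randomized and quantum complexities are $\tO(n^{1/2})$ and $\tO(n^{1/3})$.
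\end{proof}

\section{Consequences}\label{sec:consequences}

In this section, all graphs have degree polylogarithmic in $n$.

\subsection{Expanders and grids}

\begin{theorem}\label{thm:dimension}
Let $0<\gamma\leq1$ with $1/\gamma$ polylogarithmic in $n$. If $|\partial S|\geq\gamma|S|^{1/2}$ whenever $|S|\leq n/2$, then $R[LS(G)]\in\tTh(n^{1/2})$. If $|\partial S|\geq\gamma|S|^{2/3}$ whenever $|S|\leq n/2$, then $Q[LS(G)]\in\tTh(n^{1/3})$.
\end{theorem}

\begin{proof}
The constant function $\mu=\gamma^p$ is $p$-admissible, so $\gamma^pn\leq M_p(G)\leq\Delta^pn$. Apply Theorems~\ref{thm:lower} and~\ref{thm:upper}.
\end{proof}

Both hypotheses hold for expanders. For fixed $d$, the grid $[k]^d$ satisfies $|\partial S|\in\Omega(|S|^{1-1/d})$ whenever $|S|\leq n/2$~\cite{BL}. Its quantum complexity is therefore $\tTh(k^{d/3})$ for every $d\geq3$. For $d=3$, this replaces the loss of $k^\delta$ in~\cite{SY} by a polylogarithmic factor.

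Size and treewidth alone could not have given a characterization. Take a cubic expander on $k$ vertices, and subdivide each edge $k$ times. Like the grid $[k]^2$, this graph has $\Theta(k^2)$ vertices and treewidth $\Theta(k)$. For any admissible $\mu$, we can partition it into $O(k)$ single vertices and paths, where each path has two boundary edges and at most half of the mass. Hence $M_2\in O(k)$, and its randomized complexity is $\tO(k^{1/2})$. The grid has randomized complexity $\tTh(k)$.

\subsection{Quantum versus randomized algorithms}

\begin{theorem}
For graphs of polylogarithmic degree,
\[
\tOm\big(R[LS(G)]^{1/2}\big)\leq Q[LS(G)]\leq\tO\big(R[LS(G)]^{2/3}\big).
\]
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:lower} and~\ref{thm:upper}, it suffices to show that $M_2^{3/4}\leq M_{3/2}\leq M_2$. The second inequality holds because every $3/2$-admissible function is $2$-admissible. For the first, let $\mu$ be $2$-admissible with total mass $M_2$. A number that is at most $b^2$ and at most $M_2$ is also at most $b^{3/2}M_2^{1/4}$. Hence $\mu/M_2^{1/4}$ is $3/2$-admissible.
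\end{proof}

Expanders attain the upper end of this range. The grid $[k]^2$ attains the lower end, since its quantum complexity is $\tO(k^{1/2})$~\cite{Verhoeven,Zhang}.

\subsection{Estimating the complexity efficiently}

\begin{theorem}
Given a graph $G$ of polylogarithmic degree, $R[LS(G)]$ and $Q[LS(G)]$ can be approximated within polylogarithmic factors in time polynomial in $n$.
\end{theorem}

\begin{proof}
Let $\tau_p$ be the largest total mass of a function $\mu\geq0$ that satisfies~\eqref{eq:vertex} and satisfies~\eqref{eq:cut} for all $S\in\mathcal L$. The proof of Theorem~\ref{thm:lower} uses only these constraints, and $\tau_p\geq M_p(G)$. So Theorems~\ref{thm:lower} and~\ref{thm:upper} both hold with $\tau_p$ in place of $M_p(G)$.

View $\mathcal L$ as a tree whose leaves are the vertices of $G$. Give the edge above $S$ the capacity $|\partial S|^p$, and let leaf $v$ supply up to $\deg(v)^p$ units. We claim that $\tau_p$ is the maximum, over all nodes $r$ of the tree, of the largest supply that can be routed to $r$. A routable supply satisfies the constraints, because each tree edge bounds the mass on its side away from $r$. Conversely, given $\mu$, some node $r$ has the property that every component left by deleting $r$ has at most half of the mass. The side of each edge away from $r$ is then a lighter side, so $\mu$ can be routed to $r$.

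Thus $\tau_p$ is found by polynomially many maximum flow computations. Rounding the capacities and supplies up to integers changes the result by at most a factor of $2$.
\end{proof}

\subsection{EFX allocations}\label{sec:efx}

Two players have monotone integer-valued valuations $v_1,v_2$ on the subsets of a set of $m$ goods, accessed by value queries. A partition $(A_1,A_2)$ of the goods is \emph{EFX} if $v_i(A_i)\geq v_i(A_j\setminus\{g\})$ for all $i,j$ and all $g\in A_j$.

\begin{theorem}
For odd $m$, the quantum query complexity of finding an EFX allocation for two players is $2^{m/3}$, up to factors polynomial in $m$. The lower bound holds for identical submodular valuations.
\end{theorem}

\begin{proof}
Let $m=2k+1$. The Odd graph has $n=\binom{m}{k}$ vertices and deterministic complexity $\Omega(n/k)$. By Theorem~\ref{thm:speedup}, its quantum complexity is $\tOm(n^{1/3})$, which is $2^{m/3}/m^{O(1)}$.

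We now apply the reduction of~\cite{PR}. Given $f$ on the Odd graph, let $v(S)=2\min(|S|,k)$ for $|S|\neq k$, and $v(S)=2k+\delta(S)$ for $|S|=k$. They show that if $\delta(S)\in(-1,0)$ is strictly increasing in $f(S)$, then $v$ is submodular, and the smaller bundle of any EFX allocation for $v_1=v_2=v$ is a local maximum of $f$. Take $\delta(S)=(f(S)+1)/(W+2)-1$, and multiply $v$ by $W+2$ to make it integral. A quantum query to $v$ costs two queries to $f$, which proves the lower bound.

For the upper bound, we use the leximin++ order and the cut-and-choose step of~\cite{PR}. Give each partition the lexicographically smaller of the pairs $(v_1(A),|A|)$ over its two bundles $A$. Let $A$ attain this minimum, and let $B$ be the other bundle. If $v_1(B\setminus\{g\})>v_1(A)$ for some $g\in B$, then moving $g$ to $A$ increases the score. So a local maximum on the $m$-dimensional hypercube is EFX for player~1, whichever bundle she receives. Theorem~\ref{thm:upper} finds one with $2^{m/3}m^{O(1)}$ queries, and player~2 then takes the bundle she prefers.
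\end{proof}

\section{Conclusion and future work}

We determined the randomized and quantum query complexities of local search, up to polylogarithmic factors, on every graph of polylogarithmic degree. In each model, the boundary mass either makes room for a large ruler graph or yields partitions on which sampling and climbing is fast. For graphs of any degree, we found the optimal exponents relating the deterministic complexity to the other two.

Our characterization is not tight for graphs of large degree. The factor of $\Delta^2$ in Theorem~\ref{thm:lower} cannot be removed entirely: the complete graph has $M_2\in\Omega(n^3)$, although $n$ queries suffice. A characterization for all degrees would presumably have to count boundary vertices as well as boundary edges. We have also made no attempt to optimize the logarithmic factors.

Another direction is the communication version of the problem, in which the function is the sum of two privately held functions~\cite{BDN}. Lemma~\ref{lem:embed} takes a maximum at each crossing, and a maximum of sums need not split between the two parties. It would be interesting to know whether $M_2^{1/2}$ is nevertheless the right answer in that model.

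\appendix

\section{Additional proofs}\label{sec:additional}

\begin{proof}[Proof of Lemma~\ref{lem:known}]
For the deterministic bound, we maintain a set $U$ and a vertex $u$ with the invariant from the proof of Theorem~\ref{thm:upper}. In each phase, take a balanced separator $X$ for $U$ of size at most $\tw(G)+1$. Let $x$ be the best vertex of $(X\cap U)\cup\{u\}$, and query all neighbors of $x$. If none is better, output $x$.

Otherwise, let $y$ be a better neighbor. The invariant gives $y\in U$, and the choice of $x$ gives $y\notin X$. Replace $u$ by $y$, and intersect $U$ with the component of $G-X$ that contains $y$. A vertex outside the new $U$ with a neighbor in it lies either outside the old $U$ or in $X\cap U$, so the invariant is preserved. Each phase costs $O(\tw(G)+\Delta)$ queries and at least halves $U$.

For the lower bounds, let $z$ have degree $\Delta$, and let $y$ be an unknown neighbor of $z$. Set $f(y)=n+1$, and $f(v)=n-\dist(v,z)$ for all $v\neq y$. The only local maximum is $y$, so finding it is unstructured search among $\Delta$ items. This takes $\Omega(\Delta)$ randomized queries and $\Omega(\sqrt\Delta)$ quantum queries~\cite{BBBV}.
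\end{proof}

\end{document}
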